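# Decomposition of strain fields with dislocations. Application to grain boundaries in three dimensions

Claude

*Autonomous unpublished manuscript*

**Keywords:** dislocations, grain boundaries, Read–Shockley law, geometric rigidity, Γ-convergence.

**2020 MSC:** 49J45, 74B20, 74E15, 74G65.

**Abstract.** We study the dislocation energy of Lauteri and Luckhaus in every dimension $n\ge2$, with no assumption on the shape or the spacing of the dislocations. On almost every plane, a strain field is split into an elementary field and a small residual. The elementary field has its total variation bounded by the energy, and it is curl free outside a controlled number of cells of atomic size. The splitting is obtained by drawing thin rods in the crystal at all scales and following the rotations from one slice of a rod to the next. It implies that, at the energy scale of grain boundaries, strain fields converge to rotation fields which vary only by jumps. We then prove Γ-convergence to an interfacial energy. For every misorientation $\theta$ and every normal, its density lies between two multiples of $\theta\log(2+1/\theta)$. This gives an ansatz-free derivation of the Read–Shockley law in three dimensions.

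## I. Introduction

This paper concerns the passage from dislocations to grain boundaries in a nonlinearly elastic crystal. Let two grains meet along a plane, their lattices differing by a rotation of small angle $\theta$, and let $\varepsilon$ be the lattice spacing. Read and Shockley [20] computed, in linear elasticity, the energy of a periodic wall of dislocations accommodating the rotation. They found the order $\varepsilon\theta|\log\theta|$ per unit area. To derive this law, one has to start from a rotation invariant energy and show that no other arrangement of dislocations does better. Lauteri and Luckhaus [17] proposed for this purpose an energy of the form
$$\int_{\Omega\setminus K}W(A)\,dx+|K|. \tag{I.1}$$
Here the core $K$ is a union of balls of radius $\varepsilon$, the strain field $A$ is curl free outside $K$ with quantized Burgers vectors, and $W$ is comparable to $\operatorname{dist}^2(\cdot,SO(n))$.

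For $n=2$, they proved compactness and bounds of Read–Shockley type, and Fortuna, Garroni and Spadaro [11] identified the Γ-limit. To our knowledge the physical case $n=3$ has remained open. Dislocations are then curves of arbitrary shape, and the boundaries may be of tilt, twist or mixed type. The problem does not reduce to $n=2$ by slicing, because a plane can bend in $\mathbb R^3$ without being stretched. The rigidity estimates for incompatible fields [6], [18] give only the lower bound $\varepsilon\theta$, without the logarithm.

We prove two results. The first is a decomposition of the tangential part of the strain on almost every plane (Theorem II.3.1):
$$(Ae_1\,|\,Ae_2)=\mathcal A+\overline A. \tag{I.2}$$
The elementary field $\mathcal A$ has bounded variation and is curl free outside finitely many squares of side $\varepsilon$. After integration over the planes, its variation and the total side length of these squares are bounded by $\varepsilon^{-1}$ times the energy. The residual $\overline A$ tends to $0$ with $\varepsilon$.

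The method comes from the decomposition of thin rods by Blanchard and Griso [3]. They cut a rod into pieces on which the rigidity constant of [12] is uniform, compare the rotations of overlapping pieces, and interpolate. We apply this scheme to rods drawn inside the crystal. If all the slices of a closed rod are free of defects and little strained, the rod encloses a small Burgers vector, which is zero by quantization. Such rods are assembled into frames, and the frames serve as slices at the next scale. Iterating, we bound the number of defective frames of all sizes by the energy.

The second result is the Γ-convergence of (I.1), divided by $\varepsilon$, to
$$\int_{J_R}\Phi(R^+,R^-,\nu)\,d\mathcal H^{n-1},\qquad c\,f(|R^+-R^-|)\le\Phi(R^+,R^-,\nu)\le C f(|R^+-R^-|), \tag{I.3}$$
where $f(\theta)=\theta\log(2+1/\theta)$ and $R$ is a rotation field which varies only by jumps (Theorem IV.3.1). It holds for every $n\ge2$; for $n=2$ it is essentially the result of [11]. The density $\Phi$ is given by a cell formula. We do not compute the constant in front of $\theta|\log\theta|$ and, as in [17], we do not include the point group of the crystal.

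For three-dimensional models with dilute dislocations, whose energy is too small to create grains, see [7], [13]. The energy of a prescribed wall in a linear three-dimensional lattice model is computed in [14]. Rigidity for incompatible planar fields is due to [19]. We use the ball construction of [16], [21], a version of which also appears in [17], random grids as in [1], and the blow-up method of [10]. Arguments based on the lengths of well chosen segments appear in [8], and our count over scales is akin to the weak-type estimates of [4]. The notation for $BV$ functions is that of [2].

Section II establishes (I.2) and deduces a logarithmic estimate of the curl. Section III describes the limits of sequences of bounded energy. Section IV contains the constructions and the Γ-limit. A consequence of the ball construction is proved in the appendix.

## II. Decomposition of a strain field with dislocations

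Subsection II.1 fixes the model and the rigidity estimate used on cubes. Frames are introduced and counted in Subsection II.2. The decomposition is proved in Subsection II.3 and applied to the curl in Subsection II.4.

### II.1. Configurations and rigidity on a cube

Let $n\ge2$, let $\Lambda=G\mathbb Z^n$ with $G$ invertible, and let $\tau$ be the length of a shortest nonzero vector of $\Lambda$. We write $d(F)=\operatorname{dist}(F,SO(n))$ for the Frobenius norm. The density $W$ is continuous and satisfies
$$c\,d(F)^2\le W(F)\le C\,d(F)^2 .$$
Unless a subscript says otherwise, constants depend only on $n$, $\Lambda$ and $W$. We set $Q_r=(-r,r)^n$ and $\omega_r=(-r,r)^2$. The closed $r$-neighbourhood of a set $V$ is $V^r$, and $\lambda q$ is the cube $q$ dilated by $\lambda$ about its centre.

**Definition II.1.1.** A *configuration at scale $\varepsilon$* in an open set $\Omega$ is a pair $(A,S)$ with $S\subset\mathbb R^n$ closed and $A\in L^2(\Omega;\mathbb R^{n\times n})$, such that:

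- $A=0$ on the core $K=\Omega\cap S^\varepsilon$;
- on $\Omega\setminus K$, $A=\nabla u$ for a map $u$ into $\mathbb R^n/\varepsilon\Lambda$ which is locally the projection of an $H^1$ map.

Its energy in $V\subset\Omega$ is
$$\mathcal E_\varepsilon(A,S;V)=\frac1\varepsilon\int_{V\setminus K}W(A)\,dx+\frac1\varepsilon|V\cap K|.$$

The second condition says that $A$ is curl free outside $K$, with Burgers vectors in $\varepsilon\Lambda$. The change of variables $x\mapsto x/r$ replaces $\varepsilon$ by $\varepsilon/r$ and divides the energy by $r^{n-1}$.

We associate with a configuration the field
$$\beta=\chi A,\qquad \chi=\min\{1,(2\operatorname{dist}(\cdot,S)/\varepsilon-3)^+\}.$$
It equals $A$ outside $S^{2\varepsilon}$, and $|\operatorname{curl}\beta|\le C|\nabla\chi||A|$. If $V^{(n+4)\varepsilon}\subset\Omega$, then
$$\frac1\varepsilon|V\cap S^{(n+2)\varepsilon}|+\frac1\varepsilon\int_V\big(d(\beta)^2+|\beta-A|^2\big)+\int_V|\operatorname{curl}\beta|\le C\,\mathcal E_\varepsilon(A,S;V^{(n+4)\varepsilon}). \tag{II.1.1}$$
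To bound the first term, take a maximal $2\varepsilon$-separated subset of $S\cap V^{(n+2)\varepsilon}$. The open balls of radius $\varepsilon$ about its points are disjoint and lie in $K$, while those of radius $(n+4)\varepsilon$ cover $V\cap S^{(n+2)\varepsilon}$. The other terms then follow from $|A|\le\sqrt n+d(A)$.

From now on $p=1+1/n$.

**Lemma II.1.2.** *Let $q$ be a cube of side $s$, and let $\beta\in L^2(q;\mathbb R^{n\times n})$ have as curl a measure of finite mass $m_q$. Then $\beta=R+X_1+X_2$ with $R\in SO(n)$ and*
$$\|X_1\|_{L^p(q)}\le Cs^{n/p-n+1}m_q,\qquad \|X_2\|_{L^2(q)}\le C\|d(\beta)\|_{L^2(q)}. \tag{II.1.2}$$
*In particular*
$$\int_q|\beta-R|\le Cs\,m_q+Cs^{n/2}\|d(\beta)\|_{L^2(q)},\qquad \int_q\min\{|\beta-R|^2,1\}\le Cs^{n-(n-1)p}m_q^p+C\int_qd(\beta)^2. \tag{II.1.3}$$

**Proof.** By scaling we take $s=1$. The averaged Poincaré formula [15], extended to our setting by mollification, gives $\beta=\nabla v+\gamma$ with
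$$|\gamma(x)|\le C\int_q|x-y|^{1-n}\,d|\operatorname{curl}\beta|(y).$$
Since $p<n/(n-1)$, we have $\|\gamma\|_{L^p}\le Cm_q$.

The rigidity theorem with mixed growth [5, Theorem 1.1] states that if $d(\nabla v)\le g_1+g_2$ on a bounded Lipschitz domain, with $g_1\in L^p$, $g_2\in L^2$ and $1<p<2$, then $\nabla v=R+Y_1+Y_2$ with $R\in SO(n)$, $\|Y_1\|_{L^p}\le C\|g_1\|_{L^p}$ and $\|Y_2\|_{L^2}\le C\|g_2\|_{L^2}$. We apply it with $g_1=|\gamma|$ and $g_2=d(\beta)$ to get (II.1.2). Hölder's inequality and $\min\{|X_1+X_2|^2,1\}\le2|X_1|^p+2|X_2|^2$ give (II.1.3). ∎

### II.2. Rods and frames

In the rest of Section II we take $\varepsilon=1$ and $L\ge n+4$. We consider a configuration $(A,S)$ in $Q_{8L}$ with energy $E=\mathcal E_1(A,S;Q_{8L})$, and apply (II.1.1) with $V=Q_{6L}$. We set
$$M=4\cdot9^n,\qquad s_j=M^j,\qquad s_m\le L<s_{m+1},\qquad V_j=Q_{2L+s_{j+1}+\dots+s_m}\quad(0\le j\le m).$$
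Thus $Q_{2L}\subset V_j\subset Q_{4L}$.

Fix a Borel representative of $\beta$ and put
$$U(y,z)=\int_0^1\beta(y+t(z-y))(z-y)\,dt.$$
By Fubini's theorem and absolute continuity on lines, almost every $x$ has the following properties, for the segments of $Q_{6L}$ with ends in $x+\mathbb Z^n$. The integrals $U$ exist. Their sum along a closed polygon lying outside $S^2$ belongs to $\Lambda$. This sum vanishes if the convex hull of the polygon lies outside $S^2$. We only consider such points $x$.

Let $P=\{-1,0,1\}^n$, and call $a,b\in\mathbb Z^n$ *neighbours* if $|a-b|_\infty=1$. For $x\in V_j$ and $s=s_j$, the *frame* $(x,j)$ is the family of *bars* $[x+sa,x+sb]$, where $a,b$ are neighbours in $P$. Its matrix $F_j(x)$ is defined by
$$F_j(x)e_i=s^{-1}U(x,x+se_i).$$
The frame is *closed* if, for all its bars,
$$U(x+sa,x+sb)=U(x,x+sb)-U(x,x+sa).$$

Tile $\mathbb R^n$ by cubes $q$ of side $s$. For $x\in q\cap V_j$, let $R=R_j(x)$ be the rotation given by Lemma II.1.2 on $3q\subset Q_{6L}$. Let $\eta\in(0,1]$ be a constant to be fixed below. The frame is *unstrained* if
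$$\int_0^s\big[d(\beta)+\min\{|\beta-R|^2,1\}\big]\big(x+sa+t(b-a)\big)\,dt\le\eta\quad\text{for all its bars,} \tag{II.2.1}$$
$$\int_{(0,s)^2}\min\{|\beta-R|^2,1\}(x+t_1e_1+t_2e_2)\,dt\le s. \tag{II.2.2}$$

**Lemma II.2.1.** *If $(x,j)$ is closed and unstrained, then for all its bars*
$$|U(x+sa,x+sb)-sF_j(x)(b-a)|\le C\eta,\qquad |F_j(x)-R_j(x)|\le Cs^{-1/2}, \tag{II.2.3}$$
*where $C$ depends only on $n$.*

**Proof.** Let $B$ be a matrix, $\widehat B$ a nearest rotation and $v=b-a$. Since $v\cdot(R^T\widehat B-I)v=-\frac12|(\widehat B-R)v|^2$, we have
$$|v\cdot(R^TB-I)v|\le C\big(d(B)+\min\{|B-R|^2,1\}\big).$$
Put $w(a)=R^TU(x,x+sa)-sa$. The frame is closed, so (II.2.1) gives
$$|(w(b)-w(a))\cdot(b-a)|\le C\eta\quad\text{for all neighbours }a,b\in P.$$

If all these scalar products vanish, then $w$ is an infinitesimal rigid motion on the vertices of each of the $2^n$ unit cubes of $P$. Two such motions which agree on a common facet are equal, so $w$ is a single infinitesimal rigid motion. By linear algebra, and since $w(0)=0$, there is therefore a skew matrix $Z$ with $|w(a)-Za|\le C\eta$ on $P$. As $w(e_i)=sR^T(F_j(x)-R)e_i$, the first estimate follows.

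For the second, we use
$$|\beta-R|\le C\big(d(\beta)+\min\{|\beta-R|,1\}\big). \tag{II.2.4}$$
With (II.2.1) and the Cauchy–Schwarz inequality, this gives $|w(e_i)|\le C\sqrt s$. ∎

A bar of a frame of level $j+1$ is a chain of $M$ bars of level $j$. We view it as a rod whose slices are the frames of level $j$ centred on it. These centres are indexed by
$$\mathcal Y=\{Ma+i(b-a):\ a,b\text{ neighbours in }P,\ 0\le i\le M\},\qquad \#\mathcal Y\le9^n(M+1)\le\tfrac12M^2 .$$

**Definition II.2.2.** The frame $(x,0)$ is *sound* if it is unstrained and $\operatorname{dist}(x,S)>n+2$. The frame $(x,j+1)$ is *sound* if it is unstrained and all the frames $(x+s_jy,j)$, $y\in\mathcal Y$, are sound.

Note that $x\in V_{j+1}$ implies $x+s_jy\in V_j$.

**Lemma II.2.3.** *For a suitable $\eta=\eta(n,\tau)$, every sound frame is closed and its bars lie outside $S^2$. Moreover:*

*(i) if $(x,j)$ and $(x',j)$ are sound and $x'-x\in s_jP$, then $|F_j(x)-F_j(x')|\le C\eta/s_j$;*

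*(ii) if $(x,j+1)$ is sound and $y\in\mathcal Y$, then $|F_j(x+s_jy)-F_{j+1}(x)|\le1/s_j$.*

**Proof.** In this proof the constants depend only on $n$. The first assertion holds at level $0$, since $x+[-1,1]^n$ lies outside $S^2$. Assume it at level $j$ and put $s=s_j$. The two frames in (i) share the edges of a cube of side $s$, so (i) follows from (II.2.3).

Let $(x,j+1)$ be sound. Its bars are unions of bars of sound frames of level $j$, so they lie outside $S^2$. Each $y\in\mathcal Y$ is joined to $0$ by at most $2M$ steps between neighbours in $\mathcal Y$. Hence
$$|F_j(x+sy)-F_j(x)|\le CM\eta/s.$$
Summing (II.2.3) over the $M$ pieces of a bar, we get
$$|U(x+Msa,x+Msb)-MsF_j(x)(b-a)|\le CM^2\eta. \tag{II.2.5}$$

The sum of $U$ around a triangle of bars therefore has length at most $CM^2\eta$. It belongs to $\Lambda$, so it vanishes if $CM^2\eta<\tau$. Then $(x,j+1)$ is closed.

Finally, (II.2.5) gives $|F_{j+1}(x)-F_j(x)|\le CM\eta/s$. This yields (ii) if $CM\eta\le1$. ∎

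The constant $\eta$ is now fixed. Let $B_j$ be the set of $x\in V_j$ for which $(x,j)$ is not sound.

**Proposition II.2.4.** *We have $\displaystyle\sum_{j=0}^ms_j^{-2}|B_j|\le CE$.*

**Proof.** Let $T_j$ be the set of $x\in V_j$ for which $(x,j)$ is not unstrained. By Definition II.2.2,
$$|B_0|\le|T_0|+CE,\qquad |B_{j+1}|\le|T_{j+1}|+\tfrac12M^2|B_j|.$$
We multiply the second inequality by $s_{j+1}^{-2}$ and sum. This gives
$$\sum_js_j^{-2}|B_j|\le CE+2\sum_js_j^{-2}|T_j|.$$

Fix $s=s_j$ and a tile $q$. Put $k=d(\beta)\mathbf 1_{\{d(\beta)>\eta/2s\}}$. If (II.2.1) fails, the integral of $k+\min\{|\beta-R|^2,1\}$ along some bar exceeds $\eta/2$. Chebyshev's inequality and Fubini's theorem, applied to this condition and to (II.2.2), give
$$|T_j\cap q|\le\min\Big\{s^n,\ Cs\int_{3q}\big(k+\min\{|\beta-R|^2,1\}\big)\Big\}.$$
We insert (II.1.3) and use
$$\min\{s^n,s^{1+n-(n-1)p}t^p\}\le s^{1+1/p}\,t\qquad(t\ge0),$$
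which follows from $\min\{a,b\}\le a^{1-1/p}b^{1/p}$. Summing over the tiles, we obtain
$$s^{-2}|T_j|\le C\int_{Q_{6L}}\Big(s^{-1}d(\beta)\mathbf 1_{\{d(\beta)>\eta/2s\}}+s^{-1}d(\beta)^2+s^{1/p-1}|\operatorname{curl}\beta|\Big).$$
For $t>0$, the sum of $s_j^{-1}$ over the indices with $s_j>\eta/2t$ is at most $4t/\eta$. The two other series are geometric. So the sum over $j$ is bounded by $C\int_{Q_{6L}}(d(\beta)^2+|\operatorname{curl}\beta|)\le CE$. ∎

### II.3. The main theorem

We write $x=(x',z)\in\mathbb R^2\times\mathbb R^{n-2}$ and $F'=(Fe_1\,|\,Fe_2)$. If $n=2$, the variable $z$ is absent.

**Theorem II.3.1.** *There is a function $N\ge1$ on $(-L,L)^{n-2}$ with*
$$\int N(z)\,dz\le C(E+L^{n-2}) \tag{II.3.1}$$
*such that, for almost every $z$,*
$$\beta'(\cdot,z)=\mathcal A+\overline A\quad\text{in }\omega_L,$$
*where $\mathcal A\in BV(\omega_L;\mathbb R^{n\times2})$, the measure $\operatorname{curl}\mathcal A$ is carried by at most $N(z)$ closed unit squares, and*
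$$|D\mathcal A|(\omega_L)\le CN(z),\qquad \|\overline A\|_{L^1(\omega_L)}\le C\int_{\omega_{2L}}d(\beta(x',z))\,dx'+CL^{3/2}N(z)^{1/4}. \tag{II.3.2}$$

**Proof.** We set
$$N(z)=1+\sum_{j=0}^ms_j^{-2}\,\mathcal H^2\big(B_j\cap(\omega_{2L}\times\{z\})\big).$$
Then (II.3.1) is Proposition II.2.4. We fix $z$ and write $N=N(z)$.

*Step 1. A partition of the plane.* Consider the nested grids $\xi+s_j\mathbb Z^2$, with $\xi$ uniformly distributed in $[0,s_m)^2$. A square of level $j$ is called sound if the frame of level $j$ at its lower left corner is sound. Its sides are then bars of this frame. The mean number of unsound squares of all levels with lower left corner in $\omega_{2L}$ is $N-1$. We fix $\xi$ for which this number is at most $N$.

Start from the squares of level $m$ which meet $\omega_L$; there are at most $C$ of them. Divide each unsound square of positive level into its $M^2$ children, and repeat. We end with at most $CN$ squares, called *leaves*. A leaf is either sound or an unsound unit square. For a sound leaf $q$ we denote by $s_q$ its side and by $F_q$ the matrix of its frame.

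Let $q$ be a sound leaf of level $j$. By downward induction on $i<j$, Definition II.2.2 shows that the frame $(y,i)$ is sound at every node $y\in\partial q$ of the grid of level $i$. Lemma II.2.3 (ii) gives
$$|F_i(y)-F_q|\le2/s_i .$$
With (II.2.3), every grid interval $[y,y']\subset\partial q$, of any level, therefore satisfies
$$|U(y,y')-F_q(y'-y)|\le C. \tag{II.3.3}$$
With Lemma II.2.3 (i), if a sound leaf $\tilde q$ has a side contained in $\partial q$, we also get
$$|F_q-F_{\tilde q}|\le C/s_{\tilde q}. \tag{II.3.4}$$

*Step 2. The elementary field.* We put $\mathcal A=0$ on the unsound leaves. On a sound leaf $q$, the sum of $U$ around $\partial q$ vanishes. So $U$ has a potential $v$ defined at the grid nodes of $\partial q$. Let $v_q$ be the bilinear function with the values of $v$ at the four corners.

Call a grid interval $I\subset\partial q$ *divided* if it is a side of a square divided in Step 1. For such an interval, let $\lambda_I$ be the difference between the piecewise affine interpolant of $v$ on the $M$ children of $I$ and its affine interpolant on $I$. It vanishes at the ends of $I$, and $|\lambda_I|\le C$ by (II.3.3). We extend it to the square $I\times(0,|I|)\subset q$ as $\lambda_I(t_1)(1-t_2/|I|)$, where $t_2$ is the inner normal coordinate, and by zero elsewhere in $q$. We define
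$$\mathcal A=\nabla\Big(v_q+\sum_{I\subset\partial q\text{ divided}}\lambda_I\Big)\quad\text{on }q.$$

If two sound leaves share a segment, this segment is a side $[y,y']$ of the smaller one. The tangential trace of $\mathcal A$ on it equals $U(y,y')/|y'-y|$ from both sides. Hence $\operatorname{curl}\mathcal A$ is carried by the closed unsound leaves.

*Step 3. The estimates.* Let $\mathcal F$ equal $F'_q$ on each sound leaf and $0$ on the others. By (II.3.4), each interface between sound leaves contributes at most $C$ to $|D\mathcal F|$. So does each side of an unsound leaf, since $|F_q|\le C$ by (II.2.3). Thus $|D\mathcal F|(\omega_L)\le CN$.

The difference $\mathcal A-\mathcal F$ is the sum of the fields $(\nabla v_q-F_q')\mathbf 1_q$ and $\nabla\lambda_I$, each extended by zero. There are at most $CN$ of them. Each lives on a square of some side $s$, is affine on at most $M$ rectangles, and is bounded by $C/s$ because of (II.3.3). So each has total variation at most $C$ and $L^1$ norm at most $Cs$. This proves the first estimate in (II.3.2).

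On every leaf,
$$\int_q|\beta'-\mathcal F|\le C\int_qd(\beta)+Cs_q^{3/2}.$$
This is clear for an unsound leaf, and follows from (II.2.2), (II.2.3) and (II.2.4) for a sound one. Hölder's inequality gives
$$\sum_qs_q^{3/2}\le\Big(\sum_qs_q^2\Big)^{3/4}(CN)^{1/4}\le CL^{3/2}N^{1/4}.$$
There are at most $C\min\{N,L^2s_j^{-2}\}\le CN^{1/4}L^{3/2}s_j^{-3/2}$ divided intervals of level $j$. So also $\sum_I|I|\le CL^{3/2}N^{1/4}$, and the second estimate in (II.3.2) follows. ∎

### II.4. A logarithmic estimate of the curl

We fix $\phi_0\in C_c^\infty(B_{1/2})$ with $0\le\phi_0\le1$, $|\nabla\phi_0|\le1$ and $\phi_0\ge c$ on $B_{1/4}$, where $B_r$ here denotes a ball. We set
$$\psi(t)=\frac{t}{\log(2+1/t)},\qquad\psi(0)=0.$$
This function is continuous and increasing.

**Proposition II.4.1.** *Let $\phi=\phi_0(\cdot/L)$ and $\vartheta=L^{1-n}E+L^{-1}$. Then*
$$L^{1-n}\Big|\int\phi\operatorname{curl}\beta\Big|\le C\psi(\vartheta)+CL^{-1/4}. \tag{II.4.1}$$

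**Proof.** If $\vartheta\ge\vartheta_0$, for a fixed $\vartheta_0>0$, this follows from (II.1.1). So let $\vartheta$ be small. All coordinate planes play the same role, and it suffices to bound $\int J(z)\,dz$, where
$$J(z)=\int_{\omega_L}\beta'(x',z)\,\nabla_{x'}^\perp\phi(x',z)\,dx'.$$

*First case: $N(z)\le\vartheta^{1/2}L$.* We apply Lemma A of the appendix to $\mathcal A$, with $\rho=2\vartheta^{1/2}L$ and $\rho_1=\vartheta^{1/4}L$. With (II.3.2) it gives
$$|J(z)|\le\frac{CN(z)}{\log(1/\vartheta)}+\frac CL\int_{\omega_{2L}}d(\beta(x',z))\,dx'+CL^{3/4}.$$
By (II.3.1), and since $\int_{Q_{2L}}d(\beta)\le CL^{n/2}E^{1/2}\le CL^{n-1/2}$, these planes contribute at most $CL^{n-1}(\psi(\vartheta)+L^{-1/4})$.

*Second case: $N(z)>\vartheta^{1/2}L$.* This does not occur for $n=2$ and $\vartheta$ small. For $n\ge3$, these planes fill a set $H\subset Q_L$ with $|H|\le C\vartheta^{1/2}L^n$, by (II.3.1). Subtracting a constant matrix from $\beta$ does not change $J(z)$. By Lemma II.1.2 on $Q_L$, their contribution is at most
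$$L^{-1}\big(|H|^{1-1/p}\|X_1\|_{L^p}+CL^{n/2}\|X_2\|_{L^2}\big)\le C\vartheta^{\frac1{2(n+1)}}E+CL^{n-3/2}.$$
This is also bounded by $CL^{n-1}(\psi(\vartheta)+L^{-1/4})$. ∎

## III. Asymptotic behaviour of a sequence of strain fields

Let $\Omega$ be bounded and open. In this section $(A_\varepsilon,S_\varepsilon)$ is a sequence of configurations in $\Omega$, at scales $\varepsilon\to0$, with bounded energy. Passing to a subsequence, we assume that the measures $\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;\cdot)$ converge weakly* in $\Omega$ to a measure $\mu$.

We denote by $\mathcal P(\Omega)$ the set of $R\in BV(\Omega;SO(n))$ such that
$$DR=[R]\otimes\nu\,\mathcal H^{n-1}\llcorner J_R,\qquad [R]=R^+-R^- .$$
The function $f(t)=t\log(2+1/t)$ is increasing. It is subadditive because $f(t)/t$ decreases.

### III.1. Compactness

The following lemma is a known consequence of rigidity for incompatible fields (compare [18]).

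**Lemma III.1.1.** *A subsequence of $A_\varepsilon$ converges in $L^2(\Omega)$ to some $R\in BV(\Omega;SO(n))$, and*
$$|DR|\le C|\operatorname{curl}R|\le C\mu. \tag{III.1.1}$$

**Proof.** Let $V\Subset\Omega$ and cover it by a grid of small mesh $s$. By (II.1.1) and (II.1.3), $\beta_\varepsilon$ is within $C_V(s+\sqrt\varepsilon)$ in $L^1(V)$ of a rotation field constant on the cubes of the grid; here $C_V$ also depends on the energy bound. So a subsequence of $\beta_\varepsilon$, and hence of $A_\varepsilon$, converges in measure to a rotation field $R$. Since $d(A_\varepsilon)\to0$ in $L^2(\Omega)$, the convergence of $A_\varepsilon$ holds in $L^2(\Omega)$. Estimate (II.1.1) gives $|\operatorname{curl}R|\le C\mu$.

We now apply (II.1.3) to $R$ itself, for which $d(R)=0$. If $\varrho_s$ is a standard mollifier supported in $Q_s$, it gives
$$|\nabla(R*\varrho_s)(x)|\le Cs^{-n}|\operatorname{curl}R|(x+Q_s).$$
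Integrating and letting $s\to0$ proves the first inequality in (III.1.1). ∎

### III.2. Structure of the limit

For $\mathcal H^{n-1}$-almost every $x\in J_R$, the blow-ups $r^{1-n}\mu(x+r\,\cdot)$ converge to $\sigma(x)\mathcal H^{n-1}\llcorner\nu(x)^\perp$, where $\sigma(x)<\infty$ and
$$\int_{J_R}\sigma\,d\mathcal H^{n-1}\le\mu(\Omega). \tag{III.2.1}$$
This is Besicovitch's differentiation theorem on the rectifiable sets $\{|[R]|>1/k\}$, which have finite measure.

**Theorem III.2.1.** *The limit $R$ belongs to $\mathcal P(\Omega)$, and $f(|[R]|)\le C\sigma$ almost everywhere on $J_R$.*

**Proof.** Let $x+\overline{Q}_{8r}\subset\Omega$ and $\phi_r=\phi_0((\cdot-x)/r)$. We rescale, apply (II.4.1) with $L=r/\varepsilon$, and let $\varepsilon\to0$. This gives
$$\Big|\int\phi_r\,d\operatorname{curl}R\Big|\le Cr^{n-1}\,\psi\big(r^{1-n}\mu(x+\overline Q_{8r})\big). \tag{III.2.2}$$

*The diffuse part.* Write $\operatorname{curl}R=h\mu$ with $h$ bounded. Let $\Theta$ be the set of points where $\limsup_{r\to0}r^{1-n}\mu(x+Q_r)>0$. It is σ-finite for $\mathcal H^{n-1}$.

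For $\mu$-almost every $x$, the point $x$ is a Lebesgue point of $h$ and $\liminf_{r\to0}r^{-n}\mu(B_r(x))>0$. The latter provides radii $r_i\to0$ with
$$\mu(B_{9\sqrt n\,r_i}(x))\le C\mu(B_{r_i/4}(x))\le C\int\phi_{r_i}\,d\mu .$$
If $x\notin\Theta$, the right-hand side of (III.2.2) is $o(\int\phi_{r_i}d\mu)$, because $\psi(t)=o(t)$ at $0$. Hence $h(x)=0$. By (III.1.1), $DR$ is concentrated on $\Theta$. It therefore reduces to its jump part [2, Proposition 3.92].

*The jump part.* At almost every $x\in J_R$, we divide (III.2.2) by $r^{n-1}$ and let $r\to0$. The left-hand side tends to $\int_{\nu^\perp}\phi_0\,d\mathcal H^{n-1}$ times the density of $|\operatorname{curl}R|$ on $J_R$. By (III.1.1), the number $t=|[R](x)|$ thus satisfies $t\le C\psi(\sigma(x))$.

If $t\ge\sigma^2$, then $f(t)\le2t\log(2+1/\sigma)\le C\sigma$. If $t<\sigma^2$, then $f(t)\le C\sqrt t\le C\sigma$, since $t\le2\sqrt n$. ∎

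## IV. Asymptotic behaviour of the energy

In this section $\Omega$ is a bounded Lipschitz domain. We first construct configurations with the right order of energy, then show how to glue two configurations, and finally identify the Γ-limit.

### IV.1. Walls of dislocations

Let $H$ be an affine hyperplane with unit normal $\nu$. We write $x=\bar x+t\nu$ with $\bar x\in H$. Let $R^+\ne R^-$ be rotations, $\theta=|R^+-R^-|$, and $R_H=R^\pm$ for $\pm t>0$. The next lemma is a version of the construction of [20].

**Lemma IV.1.1.** *There is $\varkappa=\varkappa(R^+,R^-,\nu)\ge2$ with the following property. For every $\varepsilon$ there is a configuration $(A,S)$ in any bounded open set, with $S\subset H$, such that $u=R^\pm x$ modulo $\varepsilon\Lambda$ for $\pm t\ge\varkappa\varepsilon$. Over every Borel set $\Gamma\subset H$ it satisfies*
$$\mathcal E_\varepsilon(A,S;\Gamma+\mathbb R\nu)+\frac1\varepsilon\int_{\Gamma+\mathbb R\nu}|A-R_H|^2\le Cf(\theta)\,\mathcal H^{n-1}(H\cap\Gamma^{\varkappa\varepsilon}). \tag{IV.1.1}$$

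**Proof.** Write $G^{-1}(R^+-R^-)x=(l_1(x),\dots,l_n(x))$. Let $a_k\le C\theta$ be the norm of the gradient of $l_k$ along $H$, and let $\zeta(t)=\min\{1,(t+\frac12)^+\}$. We put $u=R^-x+Gw$, where, if $a_k>0$,
$$w_k=t^+l_k(\nu)+\frac\varepsilon{2\pi}\arg\Big[1-\zeta\Big(\frac{a_kt}\varepsilon\Big)+\zeta\Big(\frac{a_kt}\varepsilon\Big)e^{2\pi i\,l_k(\bar x)/\varepsilon}\Big]\pmod\varepsilon .$$
The bracket vanishes only on
$$\Sigma_k=\{t=0,\ l_k(\bar x)\in\varepsilon(\mathbb Z+\tfrac12)\},$$
a family of parallel planes of codimension two with spacing $\varepsilon/a_k$. In the layer $|t|<\varepsilon/2a_k$, the bracket has modulus at least $ca_k\operatorname{dist}(x,\Sigma_k)/\varepsilon$ and gradient at most $Ca_k/\varepsilon$. Hence
$$|\nabla w_k-\mathbf 1_{\{t>0\}}\nabla l_k|\le C\varepsilon/\operatorname{dist}(x,\Sigma_k)$$
in this layer, and the left-hand side vanishes outside it.

We take $S=\bigcup_k\Sigma_k$. Per unit area of $H$, the square of the above bound integrates outside $\Sigma_k^\varepsilon$ to at most $C\varepsilon a_k\log(2+1/a_k)$, and $\Sigma_k^\varepsilon$ has volume at most $C\varepsilon a_k$.

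If $a_k=0$, then $l_k(\bar x)$ is a constant $c_k$ modulo $\varepsilon$, with $0\le c_k<\varepsilon$. We put $w_k=t^+l_k(\nu)+c_k\zeta(\theta t/\varepsilon)$, which costs at most $C\varepsilon\theta$ per unit area. Covering $\Gamma$ by period cells and using $f(a_k)\le Cf(\theta)$ gives (IV.1.1). ∎

**Proposition IV.1.2.** *Let $R\in\mathcal P(\Omega)$ be such that $\mathfrak m=f(|[R]|)\mathcal H^{n-1}\llcorner J_R$ is finite, and let $V\subset\overline\Omega$ be compact. There are configurations in $\Omega$ with $A_\varepsilon\to R$ in $L^2(\Omega)$ and*
$$\limsup_{\varepsilon\to0}\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;V\cap\Omega)\le C\,\mathfrak m(V\cap\Omega).$$

**Proof.** *First case.* Let $R$ be constant on the cubes of a grid of mesh $h$. We take $u=Rx$ away from the faces. In a layer of half-width $\varkappa\varepsilon$ over each face where $R$ jumps, we use the wall of Lemma IV.1.1. Here $\varkappa$ is the largest of the finitely many constants involved. We add to $S$ the closed $2\varkappa\varepsilon$-neighbourhood of the $(n-2)$-skeleton of the grid. It contains the overlaps and the lateral boundaries of the layers, and its volume is $O(\varepsilon^2)$. We obtain configurations with $A_\varepsilon\to R$ and
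$$\limsup_{\varepsilon\to0}\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;V\cap\Omega)\le C\sum_{\text{faces meeting }V}f(|[R]|)\,h^{n-1}. \tag{IV.1.2}$$

*Second case.* For general $R$, take diffeomorphisms $\Psi_\lambda$ tending to the identity in $C^1$ with $\Psi_\lambda(\overline\Omega)\subset\Omega$. They are given by the flow of a smooth field transversal to $\partial\Omega$. Then $R_\lambda=R\circ\Psi_\lambda$ is defined near $\overline\Omega$.

For $y\in(0,h)^n$, consider the field equal to $R_\lambda(y+hk)$ on $h(k+[0,1)^n)$, $k\in\mathbb Z^n$. On almost every line parallel to an axis, $R_\lambda$ varies only by jumps. Since $f$ is increasing and subadditive, the mean over $y$ of the sum in (IV.1.2) is at most
$$C\int_{J_{R_\lambda}\cap V^{Ch}}f(|[R_\lambda]|)\,d\mathcal H^{n-1}.$$
The mean $L^1(\Omega)$ distance to $R_\lambda$ is $O(h)$. We choose $y$ for which both quantities are at most three times their means. We then let $h\to0$ and $\Psi_\lambda\to\mathrm{id}$, and conclude by a diagonal argument. ∎

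### IV.2. Gluing two configurations

Let $q$ be an open cube of side $r$, of any orientation, and let $0<\delta<1/2$. Its *collar* is $Z=q\setminus(1-\delta)\overline q$.

**Lemma IV.2.1.** *For every $\kappa>0$ there is $C_\kappa$ with the following property. Let $C_\kappa\varepsilon\le\delta r$. Let $(A_1,S_1)$ be a configuration in an open set containing $q$, and $(A_2,S_2)$ a configuration in $q$. Denote their energies by $\mathcal E^1$ and $\mathcal E^2$. There is a configuration $(A,S)$ which coincides with the second inside, and with the first outside, a cubic shell of thickness at most $C_\kappa\varepsilon$ contained in $Z$, and such that*
$$\mathcal E_\varepsilon(A,S;q)\le\mathcal E^2(q)+\mathcal E^1(Z)+\kappa r^{n-1}+\frac{C_\kappa}{\delta r}\Big(\int_Z|A_1-A_2|^2+\varepsilon\mathcal E^1(Z)+\varepsilon\mathcal E^2(Z)\Big). \tag{IV.2.1}$$

**Proof.** By scaling we take $\varepsilon=1$. Let $g$ be the sum of $|A_1-A_2|^2$ and of the two energy densities. Tile the space by cubes of side $\ell\ge2$, oriented like $q$ and with a vertex at its centre. By averaging, there is a shell $\Sigma^*\subset Z$, concentric with $q$ and seven tiles thick, with
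$$\gamma:=\int_{\Sigma^*}g\le\frac{C\ell}{\delta r}\int_Zg .$$
Let $\Sigma$ be its middle layer. It consists of at most $C(r/\ell)^{n-1}$ tiles.

A tile $T\subset\Sigma$ is *clean* if $3T$ meets neither core. Otherwise $5T$ contains a unit ball of a core, so at most $C\gamma$ tiles are not clean. On a clean tile, $u_2-u_1$ lifts to a map $w_T\in H^1(3T;\mathbb R^n)$ with gradient $A_2-A_1$. We choose the lift whose mean lies in $y+G[0,1)^n$, where $y$ is uniformly distributed in $G[0,1)^n$.

Let $T,T'$ be touching clean tiles. If two lifts agree on $3T\cap3T'$, their means differ by at most $C_\ell(\int_{5T}g)^{1/2}$, by Poincaré's inequality. The probability that the chosen lifts disagree is therefore at most $C_\ell(\int_{5T}g)^{1/2}$. We discard the tiles which are not clean, and those whose lift disagrees with that of a touching clean tile. For a suitable $y$, the number of discarded tiles is at most $C\gamma+C_\ell(r^{n-1}\gamma)^{1/2}$. On the remaining tiles the lifts define a single map $w$, and
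$$\int_T|w|^2\le C\ell^n+C\ell^2\int_{3T}g .$$

Let $\zeta$ be $1$ inside $\Sigma$ and $0$ outside, with $|\nabla\zeta|\le1/\ell$. We put $u=u_2$ inside, $u=u_1$ outside, and $u=u_1+\zeta w$ on the remaining tiles. The set $S$ is the union of the closed discarded tiles, of the part of $S_2$ lying inside or in $\overline\Sigma$, and of the part of $S_1$ lying outside or in $\overline\Sigma$. This defines a configuration. On the remaining tiles,
$$d(A)^2\le C\big(d(A_1)^2+|A_1-A_2|^2+\ell^{-2}|w|^2\big).$$
So the energy in $q$ exceeds $\mathcal E^2(q)+\mathcal E^1(Z)$ by at most
$$C\,r^{n-1}/\ell+C_\ell\big(\gamma+(r^{n-1}\gamma)^{1/2}\big).$$
We take $\ell$ of order $1+1/\kappa$ and use Young's inequality. ∎

### IV.3. The limit model

Let $R_\nu(x)=R^\pm$ for $\pm x\cdot\nu>0$, and let $q^O=O(-\frac12,\frac12)^n$ for $O\in SO(n)$. We define
$$\Phi(R^+,R^-,\nu)=\inf\ \liminf_{k\to\infty}\mathcal E_{\varepsilon_k}(A_k,S_k;q^O). \tag{IV.3.1}$$
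The infimum is taken over all $O$ with $Oe_n=\nu$, all sequences $\varepsilon_k\to0$, and all configurations in $q^O$ with $A_k\to R_\nu$ in $L^2(q^O)$.

Clearly $\Phi(R^+,R^-,\nu)=\Phi(R^-,R^+,-\nu)$. The function $\Phi$ is lower semicontinuous, hence Borel. Indeed, if $O_k\to O$ and $\delta>0$, then $(1-\delta)q^O\subset q^{O_k}$ for large $k$; one restricts, rescales, takes a diagonal sequence and lets $\delta\to0$. Theorem III.2.1 and Lemma IV.1.1 give
$$c\,f(|R^+-R^-|)\le\Phi(R^+,R^-,\nu)\le C\,f(|R^+-R^-|). \tag{IV.3.2}$$
We set
$$\mathcal E_0(R)=\int_{J_R}\Phi(R^+,R^-,\nu)\,d\mathcal H^{n-1}\quad\text{if }R\in\mathcal P(\Omega),$$
and $\mathcal E_0=+\infty$ elsewhere in $L^2(\Omega;\mathbb R^{n\times n})$.

**Theorem IV.3.1.** *Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. The energies $\mathcal E_\varepsilon$ Γ-converge to $\mathcal E_0$, whose density satisfies (IV.3.2). More precisely:*

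- *every sequence of configurations with $\varepsilon\to0$ and bounded energy has a subsequence along which $A_\varepsilon$ converges in $L^2(\Omega)$ to some $R\in\mathcal P(\Omega)$;*
- *if $A_\varepsilon\to R$ in $L^2(\Omega)$, then $\mathcal E_0(R)\le\liminf\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;\Omega)$;*
- *for every $R$ with $\mathcal E_0(R)<\infty$, there are configurations, defined for all $\varepsilon>0$, with $A_\varepsilon\to R$ in $L^2(\Omega)$ and $\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;\Omega)\to\mathcal E_0(R)$.*

**Proof.** The first statement is contained in Lemma III.1.1 and Theorem III.2.1.

*Step 1. The lower bound.* We pass to a subsequence which realizes the lower limit, assumed finite, and use the notation of Section III. For almost every $x\in J_R$, take $O$ with $Oe_n=\nu(x)$ and radii $r_k\to0$ such that $\mu$ does not charge the boundary of $x+r_kq^O$. Then
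$$r_k^{1-n}\mu(x+r_kq^O)\to\sigma(x),\qquad R(x+r_k\,\cdot)\to R_\nu\ \text{ in }L^2(q^O).$$
We choose $\varepsilon=\varepsilon(k)$ tending to $0$ fast enough and rescale by $r_k$. This gives a sequence admissible in (IV.3.1), whose energy tends to $\sigma(x)$. Hence $\Phi\le\sigma$ on $J_R$, and (III.2.1) gives the second statement.

*Step 2. The upper bound for a flat interface.* Fix $R^+\neq R^-$, $\nu$ and $\kappa\in(0,\frac14)$. Choose $O$ and a sequence $(A_k,S_k)$ admissible in (IV.3.1), with energy at most $\Phi+\kappa$. We construct almost optimal configurations for all scales $\varepsilon$.

Start from the wall of Lemma IV.1.1 on $\nu^\perp$, and put $r=\varepsilon/\varepsilon_k$. Cover $\nu^\perp\cap q^O$, up to a margin of width $r$, by disjoint translates of $rq^O$ centred on $\nu^\perp$. In each of them, glue a rescaled copy of $(A_k,S_k)$ into the wall, using Lemma IV.2.1 with $\delta=\kappa$.

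Let $k$ be large, independently of $\varepsilon$. By (IV.1.1), the wall has energy at most $C\kappa r^{n-1}$ in each collar. The last term of (IV.2.1) is at most
$$\frac{C_\kappa}\kappa\,r^{n-1}\big(2\|A_k-R_\nu\|_{L^2(q^O)}^2+C\varepsilon_k\big)\le\kappa r^{n-1}.$$
We fix such a $k$ and let $\varepsilon\to0$. The energy over the margin tends to $0$, so
$$\limsup_{\varepsilon\to0}\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;q^O)\le\Phi(R^+,R^-,\nu)+C\kappa. \tag{IV.3.3}$$
The field $A_\varepsilon$ equals $R_\nu$ outside a slab of width $r\to0$ and has bounded energy. So $A_\varepsilon\to R_\nu$ in $L^2(q^O)$.

*Step 3. The upper bound in general.* Let $\mathcal E_0(R)<\infty$. By (IV.3.2), the measure $\mathfrak m$ of Proposition IV.1.2 is finite. Fix $\kappa\in(0,\frac14)$.

For $x\in J_R$, let $f_x=f(|[R](x)|)$ and $\kappa_x=\kappa f_x$. Let $\Phi_x$ be the value of $\Phi$ at $x$, and let $R_x$ be the flat jump through $x$ with the traces and normal of $R$. Step 2 provides an orientation $O_x$ and configurations in $q^{O_x}$ whose limiting energy is at most $\Phi_x+\kappa_x$.

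For almost every $x\in J_R$ and all small $r$, the cube $q=x+rq^{O_x}$ and its collar $Z$, with $\delta=\kappa$, satisfy $\overline q\subset\Omega$ and
$$r^{n-1}f_x\le2\,\mathfrak m(q),\qquad \mathfrak m(\overline Z)\le C\kappa\,\mathfrak m(q),\qquad r^{n-1}\Phi_x\le(1+\kappa)\int_{J_R\cap q}\Phi\,d\mathcal H^{n-1},$$
$$\int_q|R-R_x|^2\le\kappa\min\{1,\kappa_x/C_{\kappa_x}\}\,r^n .$$
By Morse's covering theorem [9], finitely many such cubes $q_i$, with centres $x_i$, sides $r_i$ and disjoint closures, cover $J_R$ up to a set of $\mathfrak m$-measure at most $\kappa$. The compact set $V=\overline\Omega\setminus\bigcup_i(1-\kappa)q_i$ then satisfies
$$\mathfrak m(V\cap\Omega)\le C\kappa(1+\mathfrak m(\Omega)).$$

We take the configurations of Proposition IV.1.2 for this $V$. In each $q_i$ we glue into them the rescaled configurations of Step 2, using Lemma IV.2.1 with the parameters $\kappa_{x_i}$ and $\delta=\kappa$. As $\varepsilon\to0$, the upper limit of the last term of (IV.2.1) is at most $\kappa_{x_i}r_i^{n-1}$. Hence
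$$\limsup_{\varepsilon\to0}\mathcal E_\varepsilon(A_\varepsilon,S_\varepsilon;\Omega)\le C\mathfrak m(V\cap\Omega)+\sum_i(\Phi_{x_i}+3\kappa_{x_i})r_i^{n-1}\le\mathcal E_0(R)+C\kappa(1+\mathfrak m(\Omega)).$$
The gluing shells have vanishing volume, so
$$\limsup_{\varepsilon\to0}\|A_\varepsilon-R\|_{L^2(\Omega)}^2\le\sum_i\int_{q_i}|R-R_{x_i}|^2\le\kappa|\Omega|.$$
A diagonal argument as $\kappa\to0$, together with Step 1, proves the third statement. ∎

We finally state the Read–Shockley law for a bicrystal.

**Corollary IV.3.2.** *Let $\theta=|R^+-R^-|>0$ and $Oe_n=\nu$. Let $e_\varepsilon$ be the infimum of (I.1) over the configurations in $q^O$ such that $A=R^\pm$ for $\pm x\cdot\nu>\frac14$. Then*
$$c\,\theta\log\Big(2+\frac1\theta\Big)\le\liminf_{\varepsilon\to0}\frac{e_\varepsilon}\varepsilon\le\limsup_{\varepsilon\to0}\frac{e_\varepsilon}\varepsilon\le C\,\theta\log\Big(2+\frac1\theta\Big),$$
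*with constants independent of $R^+$, $R^-$ and $\nu$.*

**Proof.** The upper bound is Lemma IV.1.1. For the lower bound, a sequence of almost minimizers which realizes the lower limit converges, up to a subsequence, to some $R\in\mathcal P(q^O)$. On almost every line parallel to $\nu$, the jumps of $R$ add up to $R^+-R^-$. Since $f$ is increasing and subadditive, $\int_{J_R}f(|[R]|)\,d\mathcal H^{n-1}\ge f(\theta)$. We conclude by Theorem III.2.1 and (III.2.1). ∎

**Remark.** Sections II and III use the lattice only through the fact that a nonzero Burgers vector has length at least $\tau\varepsilon$. The compactness statement, Theorem III.2.1 and the lower bound of Corollary IV.3.2 therefore hold under this weaker quantization condition.

## Appendix. A consequence of the ball construction

We use the following form of the construction of [16], [21]; see [22, Lemma 4.1 and Theorem 4.2]. Given finitely many closed discs with total radius $\rho$, there are finite families $\mathcal B(t)$, $t\ge0$, of disjoint closed discs with total radius $e^t\rho$. Their unions increase with $t$ and cover the given discs. Except at finitely many times, each disc keeps its centre and its radius satisfies $r'=r$.

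**Lemma A.** *Let $\mathcal A\in BV(\omega_L;\mathbb R^{n\times2})$, and let $\operatorname{curl}\mathcal A$ be carried by finitely many closed discs of total radius less than $\rho$. Let $\rho<\rho_1\le L/8$, and let $\phi\in C^1_c(\omega_{L/2})$ satisfy $|\phi|\le1$ and $|\nabla\phi|\le1/L$. Then*
$$\Big|\int\phi\,d\operatorname{curl}\mathcal A\Big|\le C\Big(\frac1{\log(\rho_1/\rho)}+\frac{\rho_1}L\Big)|D\mathcal A|(\omega_L).$$

**Proof.** After mollifying and enlarging the discs, we may assume that $\mathcal A$ is smooth on $\omega_{7L/8}$ and that the total radius is $\rho$. For $t\le t_1=\log(\rho_1/\rho)$, we consider only the discs of $\mathcal B(t)$ which meet the support of $\phi$. They lie in $\omega_{7L/8}$.

A constant matrix has no circulation. So the flux $b(B)=\int_B\operatorname{curl}\mathcal A$ through a disc of radius $r_B$ satisfies
$$|b(B)|\le2\pi r_B\int_{\partial B}|\nabla\mathcal A|\,d\mathcal H^1 .$$
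The annuli swept by the circles are disjoint and $r_B'=r_B$. Therefore
$$\int_0^{t_1}\sum_B|b(B)|\,dt\le2\pi|D\mathcal A|(\omega_L).$$
Choose $t$ such that $\sum_B|b(B)|\le2\pi|D\mathcal A|(\omega_L)/t_1$. On each of these discs we replace $\phi$ by its value at the centre. The resulting error is at most $(\rho_1/L)\int|\operatorname{curl}\mathcal A|$, which proves the lemma. ∎
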